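# The Boltzmann equation in Couette flow: large-data global solutions and stability at every shear rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional Boltzmann equation for cutoff Maxwell molecules around the Couette flow of rate $\alpha$, with Lees–Edwards boundary conditions. Every datum in $L^1_vC_x$, of any size, has a unique global strong solution once $\alpha$ is large enough, and this solution becomes spatially uniform exponentially fast. For every $\alpha>0$, every homoenergetic solution is nonlinearly stable under three-dimensional perturbations. Finally, the finite-energy self-similar profiles known for small $\alpha$ do not exist for large $\alpha$.

## 1. Introduction

### 1.1 Setting

Consider $\partial_tF+V\cdot\nabla_yF=Q(F,F)$. Here $Q(f,f)=Q^+(f,f)-\rho_ff$, $\rho_f=\int f\,dv$, and for finite measures $u,z$ on $\mathbb R^3$,
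$$\langle Q^+(u,z),\phi\rangle=\iiint\phi\Big(\frac{v+w}2+\frac{|v-w|}2\sigma\Big)b(n\cdot\sigma)\,d\sigma\,u(dv)z(dw),\qquad n=\frac{v-w}{|v-w|}.$$
We assume only that $b\ge0$ and $\int_{S^2}b(n\cdot\sigma)d\sigma=1$. Without changing $Q$ we take $b$ even, so that $Q^+$ is symmetric. All constants may depend on $b$.

Let $Av=\alpha v_2e_1$ with $\alpha>0$. The Lees–Edwards conditions for the Couette flow $Ay$ are
$$F(t,y+(I+tA)k,V+Ak)=F(t,y,V),\qquad k\in\mathbb Z^3 .$$
The substitution $F(t,y,V)=f(t,(I-tA)y,V-Ay)$ gives the equivalent problem
$$\mathcal Df:=\partial_tf+(I-tA)v\cdot\nabla_xf-Av\cdot\nabla_vf=Q(f,f),\qquad x\in\mathbb T^3=\mathbb R^3/\mathbb Z^3.\tag{1}$$

We work in $X=L^1(\mathbb R^3_v;C(\mathbb T^3))$, with norm $\|f\|=\int\sup_x|f|\,dv$. For measures in $v$, $\|\cdot\|$ is the total variation. A *datum* is a nonnegative $f_0\in X$ with $\iint f_0=1$. Mass, box size and collision frequency can all be normalized by scaling, so this hides no smallness: $\alpha$ is the shear rate divided by the mean collision frequency. Solutions are mild solutions, continuous in time with values in $X$.

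We write $\bar f=\int f\,dx$ and $\hat f=\int e^{-i\xi\cdot v}f\,dv$. The $x$-independent solutions $\Phi_tg_0$ of (1) are the *homoenergetic solutions*, or uniform shear flows, of Galkin and Truesdell [18].

### 1.2 Previous results

**Large data.** DiPerna and Lions [7] constructed global renormalized solutions of the Boltzmann equation. Global strong well-posedness for general large data remains open; see [11] for a recent account. Under shear of arbitrary strength, Liu, Peng and Zou [15] obtain global inhomogeneous solutions, but only near vacuum in $\mathbb R^3$.

**Stability.** Duan and Liu [8] treated one-dimensional perturbations of the self-similar shear flow, and Duan, Liu and Shen [9] treated perturbations on $\mathbb T^3$. See [6] for the Vlasov–Poisson–Boltzmann system. The results of [8, 9] require small $\alpha$ and nearly Maxwellian data. Like [15], they concern the model with $v\cdot\nabla_x$ in place of $(I-tA)v\cdot\nabla_x$, which omits advection by the Couette flow. For large $\alpha$, a transition possibly involving spatial ordering was suggested in [17], whereas simulations with Lees–Edwards conditions [16] indicated stability.

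**Self-similarity.** Finite-energy self-similar profiles exist and are attracting for small $\alpha$ [12, 5, 8, 13]. For arbitrary $\alpha$, [12, §5.1.1] gives a sufficient condition for existence. The behaviour at large $\alpha$ is left open in [5, 13].

### 1.3 New results

**Theorem 1 (large data).** For every datum $f_0$ there is $\alpha_0$ such that, for all $\alpha\ge\alpha_0$, equation (1) has a unique global solution $f\ge0$. For every $\lambda<1$,
$$\|f(t)-\bar f(t)\|\le Ce^{-\lambda t},\qquad C=C(f_0,\alpha,\lambda).$$
If all derivatives of $f_0$ lie in $X$, then $f$ is a classical solution and is $C^\infty$ in $(x,v)$.

**Theorem 2 (stability at every shear rate).** Let $\alpha>0$, $0<\lambda<1$, and let $g_0$ be any probability density on $\mathbb R^3$. There are $\varepsilon,C>0$ such that every datum with $\|f_0-g_0\|\le\varepsilon$ has a unique global solution, and
$$\|f(t)-\bar f(t)\|\le Ce^{-\lambda t}\|f_0-\bar f_0\|.$$
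If also $(1+|v|^2)(f_0-g_0)\in X$ and $\iint v(f_0-g_0)=0$, then
$$\sup_{t,x,\xi}\big|\hat f(t,x,\xi)-\widehat{\Phi_tg_0}(\xi)\big|\le C\|(1+|v|^2)(f_0-g_0)\|.\tag{2}$$

The distance in (2) is invariant under dilations of $v$, so it is unchanged in self-similar variables.

Put $\kappa=\frac34\int b(n\cdot\sigma)(1-(n\cdot\sigma)^2)d\sigma$, and define $\beta>0$ by
$$2\beta(2\beta+\kappa)^2=\tfrac23\kappa\alpha^2 .$$

**Theorem 3 (long-time behaviour).** Let $f$ be a global solution with $\int_0^\infty\|f-\bar f\|dt<\infty$, for example one from Theorem 1 or 2.

1. For every $s\geq0$, $\ \sup_{t\ge s}\|\widehat{\bar f(t)}-\widehat{\Phi_{t-s}\bar f(s)}\|_\infty\le C_\alpha\int_s^\infty\|f-\bar f\|\,dt$.
2. If $f_0$ has finite energy, the covariance matrix $P(t)$ of $\bar f(t)$ satisfies $e^{-2\beta t}P(t)\to cP_\alpha$. Here $c>0$, and $P_\alpha\ne0$ does not depend on $f$.
3. If $f_0$ has finite energy and $\alpha\ge e$, then $\int_{|v|>\alpha^{6t}}\bar f(t)\,dv\to0$.

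Moreover, suppose $\alpha\ge e$ and $\beta>6\log\alpha$. Then the homoenergetic equation has no self-similar solution $e^{-3\beta't}G(e^{-\beta't}v)$, for any $\beta'$, in which $G$ is a finite-energy probability measure other than a Dirac mass.

Since $\beta\asymp\alpha^{2/3}$, the last hypothesis holds for all large $\alpha$. The energy is then carried by a vanishing fraction of the particles.

Our $\alpha_0$ is not explicit, and we do not treat unbounded domains or other kernels. The distance in (2) is weaker than the weighted supremum norm controlled in [9] for small $\alpha$.

### 1.4 Method

The key idea of [9] is to separate the zero spatial mode from the others and to exploit a null structure. The non-decaying second moments of $\bar f$ are forced only by products of decaying nonzero modes. We extend this structure from second moments to the whole characteristic function (Proposition 9), so that no self-similar profile is needed.

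Far from equilibrium, the Maxwellian spectral gap used in [9] is unavailable, and we replace it by viscous heating. Shear and collisions make $\bar f$ almost invariant under velocity translations, and on such a background the nonzero modes decay. At large $\alpha$ this happens within a bounded number of generations of collisions, whatever the size of the datum.

Theorem 1 is a kinetic analogue of the suppression of chemotactic blow-up by mixing [14, 2]. Section 3 builds on the smoothing of the gain term and its link with the Radon transform, due to Lions and Wennberg [20], and on the iterated gain term [1]. We also use Vidav's double Duhamel iteration [19], Bobylev's identity [4], a Wild-type expansion [21], and a version of Furstenberg's unitary-representation argument [10]. The strategy of Theorem 2, to wait for the homogeneous solution to reach a stable regime, goes back to [3].

## 2. Preliminaries

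Let $M_\tau u(v)=u((I+\tau A)v)$. The propagator of $\mathcal D$ is the isometry of $X$ given by
$$U(t,s)h(x,v)=h\big(x_s,(I+(t-s)A)v\big),\qquad x_s=x-(t-s)(I-sA)v.$$
Our estimates use only that $x-x_s=(t-s)(I+\theta A)v$ for some real $\theta=\theta(t,s)$. They therefore apply equally to the model of [9], where $\theta=(t-s)/2$.

**Local theory.** We have $\|Q^+(f,g)\|\le\|f\|\|g\|$. The contraction principle gives a unique local solution, which conserves mass and continues as long as $\|f\|$ stays bounded. With $\rho=\rho_f$, define
$$p_0=0,\qquad \mathcal Dp_{j+1}+\rho p_{j+1}=Q^+(p_j,p_j),\qquad p_{j+1}(0)=f_0.\tag{3}$$
The $p_j$ are nonnegative and converge to $f$ for short times. Restarting shows that $f\ge0$. By induction, $0\le p_j\le p_{j+1}\le f$ throughout the existence interval. Homoenergetic solutions are global, because their norm is their mass.

If $f$ is a solution, so is $f(t,x+y+t(I-tA)a,v+(I-tA)a)$. The solution depends smoothly on its initial value in $X$, so differentiating in $(y,a)$ propagates all derivatives. With Sobolev embedding, this gives the regularity statement in Theorem 1.

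**Splitting the modes.** Throughout, we write
$$h=f-\bar f,\qquad q=Q^+(\bar f,\bar f),\qquad R=\overline{Q(h,h)},\qquad K_th=2Q^+(\bar f(t),h)-\rho_h\bar f(t).$$
Then
$$\mathcal D\bar f+\bar f=q+R,\qquad \mathcal Dh+h=K_th+Q(h,h)-R,\tag{4}$$
with $\|K_t\|\le3$ and $\|R\|\le\|Q(h,h)\|\le2\|h\|^2$. In particular, for $t\ge T$,
$$\Big\|\bar f(t)-\int_0^Te^{-\tau}M_\tau q(t-\tau)\,d\tau\Big\|\le e^{-T}+2\sup_{[t-T,t]}\|h\|^2.\tag{5}$$

**Flatness.** For a finite complex measure $u$, define the seminorm
$$[u]_\ell=\sup_{|a|\le\ell}\|u(\cdot+a)-u\|\le2\|u\|.$$
Let $\Pi_\ell$ be convolution with $\chi_\ell=\ell^{-3}\chi(\cdot/\ell)$, where $\chi$ is a smooth even probability density supported in the unit ball. Let $E_\ell$ be averaging over the cubes of the grid $\ell\mathbb Z^3$. The following bounds are elementary:
$$\begin{gathered}[u]_L\le(1+L/\ell)[u]_\ell,\qquad [M_\tau u]_\ell\le[u]_{(1+\alpha\tau)\ell},\\ \|u-\Pi_\ell u\|\le[u]_\ell,\qquad\|u-E_\ell u\|\le C[u]_\ell,\qquad[E_Lu]_\ell\le C(\ell/L)\|u\|.\end{gathered}\tag{6}$$

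## 3. The gain operator

Constants in this section do not depend on $\alpha$. We use the representation
$$\langle Q^+(u,\delta_w),\phi\rangle=\iint\phi\big(w+((v-w)\cdot\omega)\omega\big)B(n\cdot\omega)\,d\omega\,u(dv),\tag{7}$$
where $B(s)=2|s|b(2s^2-1)$ and $\int_{S^2}B(n\cdot\omega)d\omega=1$. Replacing $B$ by $\tilde B$ changes this measure by at most $\|B-\tilde B\|_{L^1(S^2)}\|u\|$.

The first lemma says that one collision turns flatness along a curve into flatness in all directions.

**Lemma 4.** Let $\gamma$ be a unit-speed line or circle, of curvature $\varkappa\geq0$. Let $m$ be a $W^{1,1}$ function on it, and let $u$ be the image of $m\,ds$ under $\gamma$. For every $\eta>0$,
$$\sup_w[Q^+(u,\delta_w)]_\ell\le\eta\|m\|_1+C_\eta\ell J,\qquad J=\|m'\|_1+\varkappa\|m\|_1 .$$

*Proof.* By translation and dilation, take $w=0$ and $\ell=1$. We have $\sup|m|\le J$, so $|u|(\{|v|\le2L\})\le CLJ$. In (7), replace $B$ by the weight
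$$W(s,\omega)=\tilde B(\gamma\cdot\omega/|\gamma|)\,\zeta(\gamma'\cdot\omega)\,\vartheta(|\gamma|/L).$$
Here $\tilde B$ is a smooth approximation of $B$ that vanishes near $0$. The smooth cutoff $\zeta$ vanishes near $0$ and equals $1$ outside a small neighbourhood of $0$. The smooth cutoff $\vartheta$ vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$.

Let $\mu$ be the image of $mW\,ds\,d\omega$ under $\Psi(s,\omega)=(\gamma\cdot\omega)\omega$. Choosing $\tilde B$ and then $\zeta$, depending only on $\eta$, we get
$$\|Q^+(u,\delta_0)-\mu\|\le\tfrac\eta4\|m\|_1+C_\eta LJ.$$

For $|a|=1$, put $a^\perp=a-(a\cdot\omega)\omega$ and
$$Y=\frac1{\gamma'\cdot\omega}\Big(a\cdot\omega-\frac{\gamma\cdot a^\perp}{\gamma\cdot\omega}\Big)\partial_s+\frac{a^\perp}{\gamma\cdot\omega}\cdot\nabla_\omega .$$
Direct differentiation gives $Y\Psi=a$. The $s$-component of $WY$ is bounded by $C_\eta$, and its $s$-derivative by $C_\eta(\varkappa+1/L)$. The $\omega$-component and its $\omega$-derivatives are bounded by $C_\eta/L$. Integration by parts gives
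$$\|\partial_a\mu\|\le\|\operatorname{div}(mWY)\|_1\le C_\eta(J+\|m\|_1/L),$$
with $C_\eta$ independent of $L$. Choose $L$ so that $C_\eta/L\le\eta/2$. ∎

**Corollary 5.** For all finite measures $u,z$, all $\tau\ge0$ and all $\eta,\ell,L>0$,
$$[Q^+(M_\tau\Pi_Lu,z)]_\ell\le\Big(\eta+\frac{C_\eta\ell}{L(1+\alpha\tau)}\Big)\|u\|\|z\|,\tag{8}$$
$$[Q^+(M_\tau Q^+(\delta_v,\delta_w),z)]_\ell\le\Big(\eta+\frac{C_\eta\ell}{|v-w|}\Big)\|z\|.\tag{9}$$
If $\Pi_L$ is omitted, (8) holds with the additional term $2[u]_L\|z\|$.

*Proof.* It suffices to take $z$ a Dirac mass. For the unit vector $e$ parallel to $(I-\tau A)e_2$, we have $\|\partial_eM_\tau\Pi_Lu\|\le C\|u\|/(L(1+\alpha\tau))$. Applying Lemma 4 on each line parallel to $e$ gives (8). The last assertion follows from (6).

For (9), approximate the density $b$ of the spherical measure $Q^+(\delta_v,\delta_w)$ by a smooth one. Slice the sphere into the circles $\sigma_2=\text{const}$. The shear only translates each circle, and on each one $J\le C_\eta|v-w|^{-1}(1-\sigma_2^2)^{-1/2}$. Apply Lemma 4 and integrate over $\sigma_2\in(-1,1)$. ∎

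The second lemma says that collisions do not see fast oscillations. Define
$$\mathcal N(u)=\sup_w\|Q^+(u,\delta_w)\|.$$
This seminorm is invariant under translations and mass-preserving dilations, and $|\int u|\le\mathcal N(u)\le\|u\|$.

**Lemma 6.**

(a) If $u_j$ is supported in $[0,1]^3$ and tends to $0$ weak-$*$ in $L^\infty$, then $\mathcal N(u_j)\to0$.

(b) If $u_j$ is bounded in $L^1$, $[u_j]_1\to0$ and $\inf|\xi_j|>0$, then $\mathcal N(e^{i\xi_j\cdot v}u_j)\to0$.

(c) If $|u_j|\le G_j$, where $G_j$ is bounded in $L^1$ and $[G_j]_{\ell_j}\to0$, then $\sup_w[Q^+(u_j,\delta_w)]_{\ell_j}\to0$.

*Proof.* (a) Let $\pi_\omega$ denote the image of a measure under $v\mapsto v\cdot\omega$, and put $B_w(v,\omega)=B(n\cdot\omega)$. By (7),
$$\|Q^+(u_j,\delta_w)\|\le\int_{S^2}\|\pi_\omega(u_jB_w(\cdot,\omega))\|_{L^1(\mathbb R)}d\omega.$$
The family $\{B_w\}_{w\in\mathbb R^3}$ is relatively compact in $L^1([0,1]^3\times S^2)$. For continuous $B$, pass to a subsequence along which $w$ converges, or escapes to infinity with a limiting direction, and use dominated convergence. The general case follows by approximation.

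The $u_j$ are uniformly bounded. We may therefore replace $B_w$ by one fixed kernel, and then by a bounded product $k_1(v)k_2(\omega)$. For $z_j=k_1u_j$, Plancherel's theorem gives
$$\int_{S^2}\|\pi_\omega z_j\|_2^2\,d\omega=\frac1\pi\int|\hat z_j(\xi)|^2|\xi|^{-2}d\xi\to0 .$$
Indeed, $\hat z_j\to0$ pointwise and boundedly, and $\hat z_j$ is bounded in $L^2$. The supports of $\pi_\omega z_j$ lie in a fixed interval, so (a) follows.

(b) Choose $L_j\to\infty$ with $[u_j]_{L_j}\to0$. By (6) we may replace $u_j$ by $E_{L_j}u_j$. Summing over cubes bounds the seminorm by $\|u_j\|\,\mathcal N(e^{iL_j\xi_j\cdot v}1_{[0,1]^3})$, which tends to $0$ by (a).

(c) Rescale so that $\ell_j=1$, and choose integers $L=L_j\to\infty$ with $[G_j]_{L^3}\to0$. Truncating $u_j$, with an $L^1$ error tending to zero, we may assume $|u_j|\le E_{L^3}G_j$.

On each cube of side $L^3$, the function $u_j-E_{L^2}u_j$ is bounded by the constant $2E_{L^3}G_j$ and has mean zero on each subcube of side $L^2$. Normalize, rescale, and apply (a) to the worst cube. Summing over cubes gives $\mathcal N(u_j-E_{L^2}u_j)=o(1)\|G_j\|$.

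Finally, $[E_{L^2}u_j]_L\to0$ by (6). So Corollary 5 with $\tau=0$ gives $\sup_w[Q^+(E_{L^2}u_j,\delta_w)]_1\to0$. ∎

## 4. Decay of the nonzero modes

**Proposition 7.** For $0<\lambda<1$ there is $\delta_\lambda>0$, independent of $\alpha$, with the following property. If $\|h\|\le\delta_\lambda$ and $[\bar f]_{1+\alpha}\le\delta_\lambda$ on $[t_0,t_1]$, then
$$\|h(t)\|\le\frac8{1-\lambda}e^{-\lambda(t-t_0)}\|h(t_0)\|\qquad(t_0\le t\le t_1).$$

*Proof.* Operator norms are taken on the subspace of $X$ with zero spatial mean. Let $\tau=t-s>0$, $\ell=\Lambda(1+\alpha)$ and $\Pi=\Pi_\ell$, where $\Lambda$ will be large. Write $\delta=\delta_\lambda$.

*Transport.* We have
$$\Pi U(t,s)\Pi h(x,v)=\iint m_{v,w}(z)\,h(x-\tau(I-sA)z,w)\,dz\,dw,$$
where $m_{v,w}(z)=\chi_\ell(v-z)\chi_\ell((I+\tau A)z-w)$. As a function of $z$, the factor $h$ has mean zero on every axis-parallel cube of side $1/\tau$, as one sees by integrating first in $z_1$. The $z$-integral is therefore at most $\sqrt3\,\tau^{-1}\|\nabla m_{v,w}\|_1\sup_x|h(x,w)|$. Since $\int\|\nabla m_{v,w}\|_1dv\le C(1+\alpha\tau)/\ell$, we obtain
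$$\|\Pi U(t,s)\Pi\|\le C\Lambda^{-1}(1+\tau^{-1}).\tag{10}$$

*Collisions.* The operator $K_t$ has the $x$-independent kernel $k(\cdot,w)=2Q^+(\bar f,\delta_w)-\bar f$. An operator of this kind has norm at most $\sup_w\|k(\cdot,w)\|$ on $X$. By Galilean invariance, $Q^+(\bar f,\delta_{w+a})$ is the translate by $a$ of $Q^+(\bar f(\cdot+a),\delta_w)$. Hence both $\|K_t-\Pi K_t\|$ and $\|K_t-K_t\Pi\|$ are at most
$$2[\bar f]_\ell+2\sup_w[Q^+(\bar f,\delta_w)]_\ell\le6(1+\Lambda\Lambda')\delta+2\eta+2C_\eta/\Lambda'.$$
Here we used Corollary 5 with $\tau=0$ and $L=\Lambda'\ell$, $\Lambda'\ge1$.

Given $\epsilon>0$, choose $\Lambda,\eta,\Lambda',\delta$ in that order. Together with (10), this gives
$$\|K_tU(t,s)K_s\|\le\min\{9,\epsilon+\epsilon/\tau\}.$$

*Iteration.* Let $y$ and $z$ be the suprema on $[t_0,t_1]$ of $e^{\lambda(t-t_0)}\|h(t)\|$ and $e^{\lambda(t-t_0)}\|K_th(t)\|$. Duhamel's formula for (4), and the same formula with $K_t$ applied, give
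$$y\le\|h(t_0)\|+\frac{z+4\delta y}{1-\lambda},$$
$$z\le3\|h(t_0)\|+y\int_0^\infty e^{-(1-\lambda)\tau}\min\{9,\epsilon+\epsilon/\tau\}\,d\tau+\frac{12\delta y}{1-\lambda}.$$
The integral tends to $0$ with $\epsilon$. For small $\epsilon$ and $\delta$ we get $y\le\frac4{1-\lambda}\|h(t_0)\|+\frac y2$. ∎

## 5. The zero mode

In this section $\alpha>0$ is fixed. Set
$$O_\tau\phi(\xi)=\phi((I-\tau A^T)\xi),\qquad\Gamma(\phi,\psi)(\xi)=\int b\Big(\frac{\xi\cdot\sigma}{|\xi|}\Big)\phi(\xi^+)\psi(\xi^-)\,d\sigma,$$
where $\xi^\pm=(\xi\pm|\xi|\sigma)/2$. The form $\Gamma$ is symmetric, and $|\xi^+|^2+|\xi^-|^2=|\xi|^2$. Bobylev's identity [4] states that $\widehat{Q^+(u,z)}=\Gamma(\hat u,\hat z)$. Thus $\varphi(t)=\widehat{\Phi_tg}$ solves
$$\varphi(t)=e^{-t}O_t\varphi(0)+\int_0^te^{-(t-s)}O_{t-s}\Gamma(\varphi,\varphi)(s)\,ds.\tag{11}$$
Comparisons between bounded sub- and supersolutions below follow from Gronwall's lemma, applied to the supremum of the positive part of their difference.

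### 5.1 The null structure

For a probability density $g$, put
$$\Delta_g(k)=\iint\min(1,k^2|v-w|^2)\,g(v)g(w)\,dv\,dw.$$
This function is nondecreasing in $k\geq0$, and $\Delta_g(ak)\le a^2\Delta_g(k)$ for $a\ge1$.

**Lemma 8.** Let $r(t)=D\Phi_t(g)r_0$ be the linearized flow, where $r_0\in L^1$ has integral zero.

(a) If $|\hat r_0|\le\epsilon(1-|\hat g|)$, then $|\hat r(t)|\le\epsilon$ for all $t\geq0$.

(b) If $|\hat r_0(\xi)|\le\epsilon\Delta_g(|\xi|)$, then $|\hat r(t)|\le C_\alpha\epsilon$ for all $t\geq0$.

*Proof.* The function $\hat r$ solves (11) with source $2\Gamma(\varphi,\hat r)$. The function $d=1-|\varphi|$ satisfies
$$d(t)\ge e^{-t}O_td(0)+\int_0^te^{-(t-s)}O_{t-s}\big(1-|\Gamma(\varphi,\varphi)|\big)(s)\,ds.\tag{12}$$
For $a,a'\in[0,1]$ we have $1-aa'\ge a(1-a')+a'(1-a)$. Hence $1-|\Gamma(\varphi,\varphi)|\ge2\Gamma(|\varphi|,d)$. So $d$ is a supersolution, and $|\hat r|$ a subsolution, of the same positive linear equation. This gives $|\hat r|\le\epsilon d$ and proves (a).

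For (b), comparison with the supersolution $\epsilon e^t\Delta_g(e^{\alpha t}|\xi|)$ gives $|\hat r(t,\xi)|\le C_\alpha\epsilon\Delta_g(|\xi|)$ for $t\le1$. By (a), started at time $1$, it remains to prove
$$d(1,\xi)\ge c_\alpha\Delta_g(|\xi|).\tag{13}$$
For $\zeta\in\mathbb R^3$,
$$1-\Big|\int b(n\cdot\sigma)\cos(\zeta\cdot\sigma)d\sigma\Big|\ge\frac12\int b(n\cdot\sigma)\sin^2(\zeta\cdot\sigma)d\sigma\ge c\min(1,|\zeta|^2).$$
Indeed, the last integral is positive for $\zeta\ne0$, is nondegenerate at $0$, and tends to $1/2$ at infinity. By rotation invariance, $c$ does not depend on $n$.

Taking $\zeta=|v-w|\xi/2$ in the definition of $Q^+$ gives $1-|\widehat{Q^+(G,G)}(\xi)|\ge c\Delta_G(|\xi|)$ for every probability density $G$. For $s\le1$ we have $\Phi_sg\ge e^{-1}M_sg$, and so $\Delta_{\Phi_sg}\ge c_\alpha\Delta_g$. Inserting these bounds in (12) proves (13). ∎

**Proposition 9.** Every solution of (1) on $[s,t]$ satisfies
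$$\big\|\widehat{\bar f(t)}-\widehat{\Phi_{t-s}\bar f(s)}\big\|_\infty\le C_\alpha\int_s^t\|h(\tau)\|\,d\tau .$$

*Proof.* Symmetrizing in $v$ and $w$ gives
$$\hat R(\xi)=\iiint h(x,v)h(x,w)e^{-i\xi\cdot\frac{v+w}2}\int b(n\cdot\sigma)\Big[\cos\frac{|v-w|\xi\cdot\sigma}2-\cos\frac{\xi\cdot(v-w)}2\Big]d\sigma\,dv\,dw\,dx .$$
Put $m(v)=\min(1,|\xi|^2|v|^2)$. For any $z\in\mathbb R^3$, the bracket is bounded by $2m(v-w)\le4m(v-z)+4m(w-z)$. Positivity of $f$ gives $\int|h|dx\le2\bar f$. Hence $|\hat R(\xi)|\le16\|h\|\int m(v-z)\bar f(v)dv$. Averaging over $z$ with weight $\bar f$ yields
$$|\hat R(\xi)|\le16\|h\|\,\Delta_{\bar f}(|\xi|).$$

After conjugation by $M_t$, the homoenergetic equation is an ODE in $L^1$, and $\bar f$ solves the same ODE with forcing $R$. The nonlinear variation-of-constants formula gives
$$\bar f(t)-\Phi_{t-s}\bar f(s)=\int_s^tD\Phi_{t-\tau}(\bar f(\tau))R(\tau)\,d\tau .$$
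Now apply Lemma 8(b). ∎

### 5.2 Heating

Growth of the energy does not imply that most particles become fast, so a separate argument is needed. Let $\mathcal C_c$ be the set of probability densities with
$$|\hat g(\xi)|\le\psi_0(\xi):=\exp(-c\min(1,|\xi|^2)).$$

Every probability density belongs to some $\mathcal C_c$ with $c>0$, together with all probability densities close to it in $L^1$. To see this, choose $K$ with $\int_{|v|\le K}\min(g,K)>1/2$, which is an open condition. For any phase $\theta$ and any $\xi\ne0$, the set
$$\{|v|\le K:\operatorname{dist}(\xi\cdot v-\theta,2\pi\mathbb Z)\le\epsilon\min(1,|\xi|)\}$$
has volume at most $C_K\epsilon$. Taking $\epsilon$ small gives
$$1-|\hat g(\xi)|=\min_\theta\int(1-\cos(\xi\cdot v-\theta))g\,dv\ge c_K\min(1,|\xi|^2).$$

**Lemma 10.** For every $c>0$ and $\xi\ne0$, $\ \psi(t,\xi):=\sup_{g\in\mathcal C_c}|\widehat{\Phi_tg}(\xi)|\to0$ as $t\to\infty$.

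*Proof.* *A linear majorant.* Define
$$Z\phi(\xi)=2\int b\Big(\frac{\xi\cdot\sigma}{|\xi|}\Big)\frac{|\xi^+|^2}{|\xi|^2}\,\phi\Big(|\xi|\frac{\xi^+}{|\xi^+|}\Big)d\sigma.$$
On each sphere, $Z$ is convolution with a zonal probability density. Let $T_t$ be the solution semigroup of (11) with $\Gamma(\varphi,\varphi)$ replaced by $Z\varphi$. It is given by probability kernels and commutes with dilations.

Put $\Psi=T_t\psi_0$. For $0\le a\le1$ we have $\psi_0(a\xi)\le\psi_0(\xi)^{a^2}$. By Jensen's inequality, $\Psi$ has the same property. Apply this with $a=|\xi^\pm|/|\xi|$ and use the weighted arithmetic–geometric mean inequality. The result is $\Gamma(\Psi,\Psi)\le Z\Psi$. Thus $\Psi$ is a supersolution of (11), and
$$\psi(t)\le T_t\psi_0\le e^{-c}+T_t\phi_*,\qquad\phi_*(\xi)=|\xi|^{-3/2}.\tag{14}$$

*Decay of $T_t\phi_*$.* Let $\mathcal H$ be the space of functions homogeneous of degree $-3/2$, with the $L^2(S^2)$ norm. Since $\|\phi\|_{\mathcal H}^2=3\operatorname{vol}\{|\phi|\ge1\}$, the group $O_\tau$ is unitary on $\mathcal H$.

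By the Funk–Hecke formula, the eigenvalues of the self-adjoint operator $Z$ on nonconstant spherical harmonics are less than $1$ and tend to $0$. Therefore, for some $c_0>0$,
$$\frac d{dt}\|T_t\phi\|_{\mathcal H}^2=-2\langle(I-Z)T_t\phi,T_t\phi\rangle\le-c_0\operatorname{dist}(T_t\phi,\mathbb C\phi_*)^2.$$

Suppose that unit vectors $\phi_j$ satisfy $\|T_1\phi_j\|_{\mathcal H}\to1$. Then $\operatorname{dist}(T_t\phi_j,\mathbb C\phi_*)\to0$ in $L^2(0,1)$. Since $Z\phi_*=\phi_*$,
$$T_t\phi_j-O_t\phi_j=\int_0^tO_{t-s}(Z-I)T_s\phi_j\,ds\to0\qquad(0\le t\le1).$$
Along a subsequence, $\operatorname{dist}(O_t\phi_j,\mathbb C\phi_*)\to0$ at two distinct times $t,t'$. This forces $O_{t-t'}\phi_*\in\mathbb C\phi_*$, which is false because a nontrivial shear is not conformal. So $\|T_1\|_{\mathcal H\to\mathcal H}<1$, and $T_t\phi_*\to0$ in $\mathcal H$.

*Conclusion.* Fix $\xi\ne0$. The direction of $\xi^+$ has an absolutely continuous law, so $T_t\phi_*(\xi^+)\to0$ in measure with respect to $\sigma$. By (14) and $\psi\le1$, we get $\limsup_t\Gamma(\psi,\psi)(t,\xi)\le e^{-c}$.

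The function $\psi$ is a subsolution of (11). Fatou's lemma therefore gives
$$\theta:=\sup_{\xi\ne0}\limsup_{t\to\infty}\psi(t,\xi)\le e^{-c}<1.$$
A second application gives $\theta\le\theta^2$. Hence $\theta=0$. ∎

We measure concentration in velocity by
$$I_L(g)=\iint e^{-|v-w|^2/2L^2}g(v)g(w)\,dv\,dw=(2\pi)^{-3/2}\int|\hat g(\xi/L)|^2e^{-|\xi|^2/2}d\xi .$$

**Lemma 11.** For every $\delta>0$ there are $T,L,\epsilon>0$, depending only on $\alpha$ and $\delta$, with the following property. If $\|h\|\le\epsilon$ and $I_L(\bar f)\le\epsilon$ on $[t-2T,t]$, then $[\bar f(t)]_{1+\alpha}\le\delta$.

*Proof.* Put $\ell=(1+\alpha)(1+\alpha T)$ and $e_0=e^{-T}+2\epsilon^2$. By (5) and (6),
$$[\bar f(t)]_{1+\alpha}\le2e_0+\sup_{s\in[t-T,t]}[q(s)]_\ell .$$
Insert (5) into one argument of $q(s)=Q^+(\bar f(s),\bar f(s))$. In the inner gain term, the pairs with $|v-w|\le L$ have mass at most $2\epsilon$. Applying (9) to the other pairs gives
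$$[q(s)]_\ell\le2e_0+4\epsilon+\eta+C_\eta\ell/L .$$
Choose $T$, $\eta$, $L$ and $\epsilon$ in that order. ∎

## 6. Proof of Theorem 2

Choose $c>0$ so that all probability densities near $g_0$ lie in $\mathcal C_c$. For small $\varepsilon$ this includes $\bar f_0$. Take $T,L$ and $\epsilon\le\delta_\lambda$ from Lemma 11 with $\delta=\delta_\lambda$. By Lemma 10 there is $T_1$ such that $I_L(\Phi_tg)\le\epsilon/2$ for all $t\ge T_1$ and $g\in\mathcal C_c$.

Put $t_0=T_1+2T$ and $a=\|h(0)\|\le2\varepsilon$. We may assume $a>0$. By (4) and Gronwall's lemma, $\|h(t)\|\le e^{6t}a$ as long as $\|h\|\le1$. For small $\varepsilon$ this covers $[0,t_0]$.

Let $C_0=8e^{7t_0}/(1-\lambda)$, and suppose that
$$\|h(t)\|\le2C_0ae^{-\lambda t}\quad\text{on }[0,t_1],\qquad t_1\ge t_0.$$
Proposition 9 gives $|I_L(\bar f(t))-I_L(\Phi_t\bar f_0)|\le Ca$, with $C$ independent of $t_1$. For small $\varepsilon$, both $\|h\|$ and $I_L(\bar f)$ are then at most $\epsilon$ on $[T_1,t_1]$.

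Lemma 11 now allows us to apply Proposition 7 on $[t_0,t_1]$. This improves $2C_0$ to $C_0$. By continuity, and since $\|f\|\le1+\|h\|$, the solution is global and satisfies the decay estimate.

For (2), put $r_0=\bar f_0-g_0$ and $g^\theta=g_0+\theta r_0\in\mathcal C_c$ for $0\le\theta\le1$. Since $r_0$ has zero mass and momentum,
$$|\hat r_0(\xi)|\le\|(1+|v|^2)r_0\|\min(1,|\xi|^2)\le C\|(1+|v|^2)r_0\|\,(1-|\widehat{g^\theta}(\xi)|).$$
Lemma 8(a), integrated in $\theta$, bounds $\widehat{\Phi_t\bar f_0}-\widehat{\Phi_tg_0}$. Proposition 9 bounds $\widehat{\bar f(t)}-\widehat{\Phi_t\bar f_0}$, and $|\hat h|\le\|h\|$. Adding the three bounds gives (2). ∎

The same tools improve the decay rate of any solution that is already known to homogenize.

**Corollary 12.** If a global solution satisfies $\|h(t)\|\le Ce^{-t/2}$, then $\|h(t)\|\le C_\lambda e^{-\lambda t}$ for every $\lambda<1$.

*Proof.* By Proposition 9 and Lemma 10, $\limsup_t|\widehat{\bar f(t)}(\xi)|\le C_\alpha\int_s^\infty\|h\|$ for every $s$ and every $\xi\ne0$. Hence $I_L(\bar f(t))\to0$ for every $L$. By Lemma 11, Proposition 7 applies from some time on. ∎

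## 7. Proof of Theorem 1

Let $N_0=\|f_0\|$, and fix $N>N_0$ and $T>0$. Let $[0,T_\alpha]$ be the largest subinterval of $[0,T]$ on which the solution exists and $\|f\|\le N$. In Steps 1–3, $o(1)$ refers to $\alpha\to\infty$ with $f_0,N,T$ fixed, and is uniform on $[0,T_\alpha]$.

With $p_j$ from (3), put $r_j=f-p_j\ge0$. Then
$$\mathcal Dr_{j+1}+\rho r_{j+1}=Q^+(r_j,f+p_j),\qquad r_{j+1}(0)=0.\tag{15}$$
We split $f=p+r$, with $p=p_8$ and $r=r_8$. We shall show that $r$ acts in collisions like its spatial mean, whose mass is at most $1$, and that $p$ has a decaying bound independent of $N$.

### Step 1. Late generations are flat

Let $F=\sup_xf$, and define
$$H_0(t)=M_tF(0),\qquad S_j=Q^+(H_j,2F),\qquad H_{j+1}(t)=\int_0^tM_{t-s}S_j(s)\,ds.$$
Then $\|H_j\|\le N(2NT)^j/j!$. Dropping the loss term in (1) and iterating gives $f\le\sum_{j\ge0}H_j$. Equation (15) then gives $r_i\le\sum_{j\ge i}H_j$ by induction.

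We claim that, for each $j\geq0$,
$$\int_0^{T_\alpha}[S_j(s)]_{\alpha^{j/2}}\,ds=o(1).\tag{16}$$
Use Corollary 5 with $\ell=\alpha^{j/2}$ and $L=\alpha^{(j-1)/2}$. For $\tau\ge\alpha^{-1/4}$ it gives
$$[Q^+(M_\tau u,2F)]_{\alpha^{j/2}}\le2N\big(2[u]_{\alpha^{(j-1)/2}}+(\eta+C_\eta\alpha^{-1/4})\|u\|\big).$$
Smaller values of $\tau$ contribute $O(\alpha^{-1/4})$ to the time integrals. For $j=0$, take $u=F(0)$; then $[u]_{\alpha^{-1/2}}\to0$ by continuity of translations in $L^1$. For $j\ge1$, take $u=S_{j-1}(s)$ and use the induction hypothesis. Letting $\alpha\to\infty$ and then $\eta\to0$ proves (16).

By (6) and (16), $[H_{j+1}(t)]_{\alpha^{j/2-1}}=o(1)$. Thus $H=\sum_{j\ge7}H_j$ satisfies $[H]_{\alpha^2}=o(1)$, and $0\le r\le r_7\le H$.

Let $\Sigma=Q^+(r_7,f+p_7)$ be the source term of $r$. Lemma 6(c), applied along arbitrary sequences of $(\alpha,t,x)$ with $\alpha\to\infty$, yields
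$$\sup_x[\Sigma(t,x,\cdot)]_{\alpha^2}=o(1),\qquad[Q^+(\bar r,\bar f+\bar p)]_{\alpha^2}=o(1).\tag{17}$$

### Step 2. Collisions see only the mean of $r$

We prove that, uniformly for $z\in X$,
$$\|Q^+(r-\bar r,z)\|\le o(1)\|z\|,\qquad\|\rho_r-\rho_{\bar r}\|_\infty=o(1).\tag{18}$$

Translations in $x$ commute with (1) and (3). By Gronwall's lemma, $f$ and $p_1,\dots,p_8$ all satisfy
$$\|u(t,\cdot+y,\cdot)-u(t)\|\le C_{N,T}\|f_0(\cdot+y,\cdot)-f_0\|.$$
So the Fejér means in $x$ of $r$ and $\Sigma$ converge in $X$, and those of $\rho$ converge in $C(\mathbb T^3)$, uniformly in $\alpha$ and $t$.

Denote spatial Fourier coefficients by a superscript. We have $\|Q^+(e^{2\pi ik\cdot x}r^k,z)\|\le\mathcal N(r^k)\|z\|$ and $|\int r^k|\le\mathcal N(r^k)$. It therefore suffices to show that $\mathcal N(r^k(t))=o(1)$ for each $k\ne0$.

By (15),
$$r(t,x,v)=\int_0^t\exp\Big(-\int_s^t\rho(\tau,x_\tau)\,d\tau\Big)\Sigma\big(s,x_s,(I+(t-s)A)v\big)\,ds.$$
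Replace $\rho$ and $\Sigma$ by Fejér means, and the exponential by a Taylor polynomial. The error in $X$ can be made arbitrarily small, uniformly in $\alpha$.

After this replacement, $r^k(t)$ is a finite sum of integrals over times $(\tau_0,\dots,\tau_j)\in[0,t]^{j+1}$. Each integrand is a uniformly bounded scalar times
$$e^{-i\xi\cdot v}M_{t-\tau_0}\Sigma^{k_0}(\tau_0),\qquad\xi=2\pi\sum_{i=0}^j(t-\tau_i)(I-\tau_iA^T)k_i,\qquad\sum_ik_i=k .$$

If some $k_i$ has a nonzero first component, then $\xi_1$ is a nonzero linear form in the variables $t-\tau_i$, independent of $\alpha$. Otherwise all $A^Tk_i$ vanish, and the same is true of another component of $\xi$. In both cases, the set of times where $|\xi|<\epsilon$ has measure $O(\epsilon)$, uniformly in $\alpha$.

By (6) and (17), $[M_{t-\tau_0}\Sigma^{k_0}(\tau_0)]_1=o(1)$. Lemma 6(b) shows that the seminorm $\mathcal N$ of the integrand tends to $0$ uniformly where $|\xi|\ge\epsilon$. Letting $\epsilon\to0$ proves (18).

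### Step 3. A bound independent of $N$ and $T$

Let $\rho_j=\rho_{p_j}$ and $m_j=\int\rho_j\,dx$. Since $\rho_{j-1}\le\rho_j\le\rho$, equation (3) gives
$$m_j'=\int(\rho_{j-1}^2-\rho\rho_j)\,dx\le\int(\rho_{j-1}^2-\rho_j^2)\,dx\le0\qquad(j\geq1).$$
As $m_j(0)=1$ and $\rho_0=0$, induction yields $\int_0^t\int\rho_j^2\le j$. Since $m_j$ is nonincreasing, $t\,m_j(t)^2\le j$.

For $t\ge72$ we thus have $m_8\le1/3$. By (18), for large $\alpha$,
$$\rho\ge\rho_r\ge1-m_8-o(1)\ge\tfrac12\qquad(72\le t\le T_\alpha).$$
The damping factor along any characteristic from time $s$ to time $t$ is therefore at most $e^{36}e^{-(t-s)/2}$.

If $\|p_j(t)\|\le c_je^{-t/2}$, then (3) gives the same bound for $p_{j+1}$ with $c_{j+1}=e^{36}(N_0+2c_j^2)$. Starting from $c_0=0$, we obtain
$$\|p(t)\|\le c_8e^{-t/2},\tag{19}$$
where $c_8$ depends only on $N_0$.

By (18), $Q^+(f,f)=Q^+(p+\bar r,p+\bar r)+o(1)$ in $X$. Also $\|\bar r\|\le1$ by conservation of mass. Hence, for large $\alpha$,
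$$\|f(t)\|\le e^{36}\big(N_0+2(c_8+1)^2+2\big)=:N_1\qquad(t\le T_\alpha).$$
Now fix $N=N_1+1$. By continuity, $T_\alpha=T$ for every fixed $T$ and all sufficiently large $\alpha$.

The right side of the equation for $h$ in (4) is the mean-zero part of $Q^+(h,f+\bar f)-\rho_hf$. Write $h=(p-\bar p)+(r-\bar r)$. By (18) and (19), this right side has norm at most $Ce^{-t/2}+o(1)$. Also $q=Q^+(\bar p,\bar p)+Q^+(\bar r,\bar f+\bar p)$. Duhamel's formula and (17) therefore give
$$\|h(t)\|+[q(t)]_{\alpha^2}\le C_2e^{-t/2}+o(1)\qquad(0\le t\le T),\tag{20}$$
where $C_2$ depends only on $N_0$.

### Step 4. Continuation to all times

Let $\theta=\min(\delta_{1/2}/9,1/40)$ and $T_1=\log(1/\theta)$. By (20) there is $t_0\ge T_1$ such that, for all large $\alpha$, both $\|h\|$ and $[q]_{\alpha^2}$ are at most $\theta/32$ on $[t_0-T_1,t_0]$. Suppose that
$$\|h\|\le\theta,\qquad[q]_{\alpha^2}\le\theta\qquad\text{on }[t_0-T_1,t_1].\tag{21}$$
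We improve both bounds for $t\in[t_0,t_1]$.

For $\alpha\ge1$, (6) gives $[M_\tau q]_{1+\alpha}\le(3+2\tau)[q]_{\alpha^2}$. The error in (5), with $T=T_1$, is at most $2\theta$. Hence
$$[\bar f(t)]_{1+\alpha}\le4\theta+5\theta\le\delta_{1/2}.$$
Proposition 7 now gives
$$\|h(t)\|\le\tfrac\theta2e^{-(t-t_0)/2}.\tag{22}$$

Next, let $u=\int_0^{T_1}e^{-\tau}M_\tau\Pi_{\alpha^2}q(t-\tau)\,d\tau$. Then $\|u\|\le1$ and $\|\bar f(t)-u\|\le3\theta$. Write
$$q(t)=Q^+(\bar f-u,\bar f-u)+Q^+(u,2\bar f-u).$$
By (8) with $\ell=L=\alpha^2$,
$$[q(t)]_{\alpha^2}\le18\theta^2+3\eta+3C_\eta\int_0^\infty\frac{e^{-\tau}}{1+\alpha\tau}\,d\tau .$$
We have $18\theta^2\le0.45\,\theta$. Take $\eta=\theta/100$. The right side is then at most $\theta/2$ for all $\alpha$ above a threshold independent of $t_1$.

Both quantities in (21) are continuous in time, so (21) persists on the whole existence interval. Since $\|f\|\le1+\theta$ there, the solution is global. Estimate (22) and Corollary 12 complete the proof. ∎

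## 8. Proof of Theorem 3

Part 1 is Proposition 9.

**Part 2.** Here we use the second-moment null structure of [9]. Finite energy propagates by Gronwall's lemma, since $\rho$ is bounded on bounded time intervals. Let $m=\int v\bar f\,dv$, so that $m'=-Am$, and put
$$\mathsf P=\int(v-m)\otimes(v-m)f\,dv,\qquad j=\int(v-m)f\,dv=\int(v-m)h\,dv.$$
Let $^\circ$ denote the traceless part of a matrix. Integrating $\sigma\otimes\sigma$ against $b$ gives the classical identity [18]
$$\int(v-m)\otimes(v-m)\,Q(f,f)\,dv=-\kappa(\rho\mathsf P-j\otimes j)^\circ.$$
Therefore
$$P'=-AP-PA^T-\kappa P^\circ+\mathcal E,\qquad\mathcal E=-\kappa\int(\rho_h\mathsf P-j\otimes j)^\circ dx .$$
Put $E=\operatorname{tr}P$. By Cauchy–Schwarz and $\int|h|dx\le2\bar f$, we have $\int|j|^2dx\le2\|h\|E$. Hence $|\mathcal E|\le C\|h\|E$.

When $\mathcal E=0$, the system contains the closed block
$$E'=-2\alpha P_{12},\qquad P_{12}'=-\alpha P_{22}-\kappa P_{12},\qquad P_{22}'=-\kappa P_{22}+\kappa E/3 .$$
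Its eigenvalues solve $z(z+\kappa)^2=\frac23\kappa\alpha^2$. They are $2\beta$ and a complex pair with real part $-\kappa-\beta$. The remaining variables $P_{33}-P_{22}$, $P_{23}$, $P_{13}$ contribute only the eigenvalue $-\kappa$.

With $a=\alpha/(2\beta+\kappa)$, a left eigenvector for $2\beta$ is
$$W(P)=E-2aP_{12}+2a^2P_{22}.$$
It corresponds to the positive definite form $(v_1-av_2)^2+(1+a^2)v_2^2+v_3^2$, so $W\asymp E$. Thus
$$(\log W)'=2\beta+O(\|h\|),$$
and $e^{-2\beta t}W$ tends to a limit $c\in(0,\infty)$.

It follows that $e^{-2\beta t}\mathcal E$ is integrable. By Duhamel's formula, the other spectral components of $e^{-2\beta t}P$ tend to zero. This proves Part 2, with $P_\alpha$ the eigenvector for $2\beta$ normalized by $W(P_\alpha)=1$.

**Part 3.** Let $\nu=1/\log\alpha\le1$ and $\mu(t)=\int|v|^\nu\bar f\,dv$. Conservation of energy in a collision gives $|v'|^\nu\le|v|^\nu+|w|^\nu$ for each outgoing velocity $v'$. In the equation
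$$\mathcal D\bar f+\bar f=\overline{Q^+(f,f)-\rho_hf},$$
the absolute value of the right side therefore has $\nu$-th moment at most $(2+3\|h\|)\mu$.

The operator $e^{-\tau}M_\tau$ multiplies such moments by at most
$$e^{-\tau}(1+\alpha\tau)^\nu\le e^{-\tau}\alpha^\nu(1+\tau)\le e.$$
Hence $\mu(t)\le e\mu(0)+e\int_0^t(2+3\|h\|)\mu\,ds$, and Gronwall's lemma gives
$$\mu(t)\le C\exp(2et).\tag{23}$$
Since $(\alpha^{6t})^\nu=e^{6t}$ and $2e<6$, Markov's inequality proves Part 3.

**Nonexistence of profiles.** The last two computations apply, with $h=0$, to measure-valued homoenergetic solutions of finite energy. Suppose such a solution is self-similar with rate $\beta'$, and its profile $G$ is not a Dirac mass.

Then $W(P(0))>0$ and $W'=2\beta W$, which forces $\beta'=\beta$. Self-similarity now gives $\mu(t)=e^{\nu\beta t}\mu(0)$ with $\mu(0)>0$. If $\beta>6\log\alpha$, this contradicts (23). ∎

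## References

1. F. Abrahamsson, Strong $L^1$ convergence to equilibrium without entropy conditions for the Boltzmann equation, *Comm. PDE* 24 (1999).
2. J. Bedrossian, S. He, Suppression of blow-up in Patlak–Keller–Segel via shear flows, *SIAM J. Math. Anal.* 49 (2017).
3. L. Arkeryd, R. Esposito, M. Pulvirenti, The Boltzmann equation for weakly inhomogeneous data, *Comm. Math. Phys.* 111 (1987).
4. A. V. Bobylev, The theory of the nonlinear spatially uniform Boltzmann equation for Maxwell molecules, *Soviet Sci. Rev. C* 7 (1988).
5. A. V. Bobylev, A. Nota, J. J. L. Velázquez, Self-similar asymptotics for a modified Maxwell–Boltzmann equation in systems subject to deformations, *Comm. Math. Phys.* 380 (2020).
6. Z. Chang, M. Zhong, Global stability and energy growth in the sheared Vlasov–Poisson–Boltzmann system, arXiv:2608.13356.
7. R. J. DiPerna, P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, *Ann. of Math.* 130 (1989).
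8. R. Duan, S. Liu, The Boltzmann equation for uniform shear flow, *Arch. Ration. Mech. Anal.* 242 (2021).
9. R. Duan, S. Liu, S. Shen, Global stability of the inhomogeneous sheared Boltzmann equation in torus, arXiv:2509.13921.
10. H. Furstenberg, Noncommuting random products, *Trans. Amer. Math. Soc.* 108 (1963).
11. L. He, J.-C. Jiang, J.-I. Kim, D. Lee, S. Park, A kinetic concentration criterion for large-data Boltzmann dynamics, arXiv:2610.12093.
12. R. D. James, A. Nota, J. J. L. Velázquez, Self-similar profiles for homoenergetic solutions of the Boltzmann equation: particle velocity distribution and entropy, *Arch. Ration. Mech. Anal.* 231 (2019).
13. B. Kepka, Self-similar profiles for homoenergetic solutions of the Boltzmann equation for non-cutoff Maxwell molecules, arXiv:2103.10744.
14. A. Kiselev, X. Xu, Suppression of chemotactic explosion by mixing, *Arch. Ration. Mech. Anal.* 222 (2016).
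15. S. Liu, H. Peng, J. Zou, Boltzmann equations with dilatation and shear: global well-posedness and stability, arXiv:2611.07340.
16. J. M. Montanero, A. Santos, V. Garzó, Analysis on the stability of the uniform shear flow from a Monte Carlo simulation of the Boltzmann equation, *Phys. Lett. A* 203 (1995).
17. A. Santos, V. Garzó, J. J. Brey, J. W. Dufty, Singular behavior of shear flow far from equilibrium, *Phys. Rev. Lett.* 71 (1993).
18. C. Truesdell, R. G. Muncaster, *Fundamentals of Maxwell's Kinetic Theory of a Simple Monatomic Gas*, Academic Press, 1980.
19. I. Vidav, Spectra of perturbed semigroups with applications to transport theory, *J. Math. Anal. Appl.* 30 (1970).
20. B. Wennberg, Regularity in the Boltzmann equation and the Radon transform, *Comm. PDE* 19 (1994).
21. E. Wild, On Boltzmann's equation in the kinetic theory of gases, *Proc. Cambridge Philos. Soc.* 47 (1951).
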